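\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Euclidean distortion, dense expanders, and uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B07, 46B20, 46B85}
\keywords{Banach--Mazur distance, type and cotype, twisted sums, expanders}

\begin{abstract}
For every $\e>0$ we construct a uniformly convex Banach space that has, for every $n\ge2$, an $n$-dimensional subspace at distance at least a constant multiple of $\sqrt n/(\log n)^{\e}$ from Euclidean space. This answers negatively the long-standing question whether nontrivial type improves John's bound $\sqrt n$ by a power of $n$, a hypothesis that underlies several fixed point and non-embedding theorems. The same construction shows that the classical bound $n^{1/p-1/q}$ for spaces of type $p$ and cotype $q$ is optimal whenever it improves on John's. When $1/p-1/q\ge1/2$ we also determine the worst rate at which averaging over a dense expander contracts functions with values in such a space.
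\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We show that a uniformly convex Banach space can have finite dimensional subspaces that are almost as far from Euclidean space as any normed space can be. The question of how close such a space must be to Hilbert space is a basic one in the study of group actions. Naor and Silberman~\cite{NS} proved that Gromov's random groups have a fixed point on every uniformly convex space that satisfies suitable Poincar\'e inequalities, and they verified these inequalities by comparing the space with Hilbert space, through extrapolation and embeddings. Comparison with Hilbert space is also the mechanism behind much of the work on Lafforgue's strong property (T)~\cite{Laf08,dLdlS,dLMdlS}. In all of these settings one would like to know what comparison is available for \emph{every} uniformly convex space.

The classical way to quantify this is as follows. For a real Banach space $X$ let
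\[
d_n(X)=\sup\big\{d(E,\ell_2^n):\ E\subseteq X,\ \dim E=n\big\},
\]
where $d(\cdot,\cdot)$ is the Banach--Mazur distance. John's theorem gives $d_n(X)\le\sqrt n$. Milman and Wolfson~\cite{MW} proved that $d_n(X)=o(\sqrt n)$ if and only if $X$ has nontrivial type, as every uniformly convex space does. If $X$ has type $p$ and cotype $q$, then by the work of Tomczak-Jaegermann~\cite{TJ79} and K\"onig, Retherford and Tomczak-Jaegermann~\cite{KRT},
\begin{equation}\label{eq:KRT}
d_n(X)\lesssim_X n^{\frac1p-\frac1q}.
\end{equation}
This improves on John's bound only if $\frac1p-\frac1q<\frac12$. It is a well known problem whether every Banach space of nontrivial type satisfies
\begin{equation}\label{eq:poly}
d_n(X)\lesssim_X n^{\beta}\qquad\text{for some }\beta<\tfrac12;
\end{equation}
see~\cite[\S27]{TJbook} and~\cite[Sec.~5]{dLdlS}. De Laat and de la Salle~\cite{dLdlS} showed that if $X$ satisfies~\eqref{eq:poly}, then for $m$ large the expanders $\mathrm{SL}_m(\Z/i\Z)$ do not embed coarsely into $X$. Under the same hypothesis de Laat, Mimura and de la Salle~\cite{dLMdlS} obtained strong property (T) and fixed point theorems for simple Lie groups of large rank. On the side of examples, $\ell_p$ and $\ell_q$ show that the exponent in~\eqref{eq:KRT} cannot be smaller than $\max\{\frac1p-\frac12,\frac12-\frac1q\}$, a number that is always less than $\frac12$. We know of no earlier example with a larger exponent.

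For $\alpha\in(0,1)$ and $n\ge2$ write
\[
\Delta_\alpha(n)=
\begin{cases}
n^{\alpha}&\text{if }\alpha<\frac12,\\[2pt]
\sqrt n\,/(\log n)^{1-\alpha}&\text{if }\alpha\ge\frac12 .
\end{cases}
\]
Our main result is:

\begin{thm}\label{thm:main}
Let $1<p<2<q<\infty$ and $\alpha=\frac1p-\frac1q$. There is a separable uniformly convex Banach space $X_{p,q}$ of type $p$ and cotype $q$ such that for every $n\ge 2$,
\begin{enumerate}
\item $d_n(X_{p,q})\gtrsim_{p,q}\Delta_\alpha(n)$;
\item $X_{p,q}$ has a subspace $F$ of dimension at most $n$ such that every projection from $X_{p,q}$ onto $F$ has norm $\gtrsim_{p,q}\Delta_\alpha(n)$.
\end{enumerate}
\end{thm}

Thus~\eqref{eq:KRT} is sharp up to a constant factor when $\alpha<\frac12$, and~\eqref{eq:poly} fails for some uniformly convex space of type $p$ and cotype $q$ as soon as $\alpha\ge\frac12$. Letting $p\to1$ and $q\to\infty$ we obtain, for every $\e>0$, a uniformly convex space with
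\[
d_n(X)\gtrsim_\e\frac{\sqrt n}{(\log n)^{\e}}.
\]
By the second assertion, the bound $\sqrt n$ of Kadec and Snobar for projections is nearly attained in the same space. The fixed point property of higher rank lattices on all uniformly convex spaces has been established by other methods~\cite{Opp,dLdlS23}. Theorem~\ref{thm:main} shows that it could not have been reached by verifying~\eqref{eq:poly}.

The growth of $d_n(X)$ is tied to the eigenvalues of nuclear operators~\cite{JKMR,KRT}. By a theorem of Grothendieck these are square summable on every Banach space, and they are summable on Hilbert space. Uniform convexity does not improve Grothendieck's exponent.

\begin{cor}\label{cor:nuclear}
If $\frac1p-\frac1q\ge\frac12$, then there is a nuclear operator on $X_{p,q}$ whose sequence of eigenvalues does not belong to $\ell_r$ for any $r<2$.
\end{cor}

The obstruction in Theorem~\ref{thm:main} comes from a graph. Say that a bipartite graph $G$ with sides $U,V$ is \emph{half-dense} if $|U|=|V|=N$ and $G$ is $(N/2)$-regular. Let $\lambda_X(G)$ be the least $\lambda$ such that every $f:U\to X$ with $\sum_uf(u)=0$ satisfies
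\[
\sum_{v\in V}\Big\|\frac2N\sum_{u\sim v}f(u)\Big\|^2\le\lambda^2\sum_{u\in U}\|f(u)\|^2 .
\]
So $\lambda_\R(G)$ is the normalized second singular value of $G$. Vector-valued quantities of this kind control Poincar\'e inequalities, and Banach space versions of \.Zuk's fixed point criterion ask that they be small for the links of a complex. For graphs built from characters of abelian groups, Bourgain's Hausdorff--Young inequality~\cite{Bou} gives polynomial decay in every space of nontrivial type, a fact exploited by Lafforgue~\cite{Laf09}. For general graphs the decay is only logarithmic, and we find its exact rate.

\begin{thm}\label{thm:graphs}
Let $1<p<2<q<\infty$ and $\alpha=\frac1p-\frac1q$.
\begin{enumerate}
\item If $X$ has type $p$ and cotype $q$, then every half-dense graph $G$ satisfies
\[
\lambda_X(G)\lesssim_{X,p,q}\Big(\log\frac{2}{\lambda_\R(G)}\Big)^{\alpha-1}.
\]
\item If $\alpha\ge\frac12$, then for every $n\ge2$ there is a half-dense graph $G_n$ on $4n$ vertices with
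\[
\lambda_\R(G_n)\lesssim\frac1{\sqrt n}\qquad\text{and}\qquad\lambda_{X_{p,q}}(G_n)\asymp_{p,q}(\log n)^{\alpha-1}.
\]
\end{enumerate}
\end{thm}

The space $X_{p,q}$ is a twisted sum, in the tradition of Enflo, Lindenstrauss and Pisier~\cite{ELP} and Kalton and Peck~\cite{KP}. It has a subspace isomorphic to an $\ell_2$-sum of the spaces $\ell_q^n$, and the quotient is isomorphic to an $\ell_2$-sum of the spaces $\ell_p^n$. The new ingredient is the map that twists them. Let $A$ be a random $n\times n$ matrix of signs. It factors through Hilbert space only with norm of order $\sqrt n$. On the other hand, $A$ sends a vector with $s$ nonzero entries to a vector that is small outside of $s$ coordinates. If we keep only these large coordinates of $Ax$, separately for each dyadic sparsity level of $x$, we get a nonlinear map $\Omega$. We prove that $\Omega$ is almost linear from $\ell_p^n$ to $\ell_q^n$, and that $A-\Omega$ is small from $\ell_p^n$ to $\ell_\infty^n$. It follows that $A$ factors cheaply through the twisted sum defined by $\Omega$.

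We end this introduction with what is not proved here. When $\alpha\ge\frac12$ some power of $\log n$ must be lost in Theorem~\ref{thm:main}, and Proposition~\ref{prop:upper} shows that our exponent $1-\alpha$ is within a factor $2$ of the best one. We do not determine the best exponent for $d_n(X)$, as we do for $\lambda_X(G)$. Also, the graphs of Theorem~\ref{thm:graphs} have unbounded degree, so our results do not decide whether the bounded degree Poincar\'e inequalities of~\cite{NS} hold in $X_{p,q}$.

\medskip
\noindent{\bf Overview of the structure of this paper.} Section~\ref{sec:background} collects the facts on type, cotype and extensions of Banach spaces that we use. In Section~\ref{sec:matrices} we define $\Omega$ and prove the key estimate, Proposition~\ref{prop:key}. The space is constructed in Section~\ref{sec:space}, where Theorem~\ref{thm:main} and Corollary~\ref{cor:nuclear} are proved. Section~\ref{sec:graphs} contains the proof of Theorem~\ref{thm:graphs}, and Section~\ref{sec:upper} the upper bound on $d_n(X)$.

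\medskip
\noindent{\bf Asymptotic notation.} We write $a\lesssim b$ or $b\gtrsim a$ if $a\le Cb$ for an absolute constant $C$. Subscripts list the parameters on which $C$ may depend, and $a\asymp b$ means that both inequalities hold. The $\ell_r$ norm on $\R^n$ is $|\cdot|_r$, and $r'=r/(r-1)$. For a matrix, $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{S_1}$ are the Euclidean operator norm, the Hilbert--Schmidt norm and the trace norm.

\section{Background on type, cotype and extensions}\label{sec:background}

Let $\e_1,\e_2,\dots$ be independent uniform signs. A Banach space $X$ has \emph{type} $p\in[1,2]$, respectively \emph{cotype} $q\in[2,\infty)$, if there is a constant $T$, respectively $C$, such that for all $x_1,\dots,x_N\in X$,
\[
\Big\|\sum_i\e_ix_i\Big\|_{L_2(X)}\le T\Big(\sum_i\|x_i\|^p\Big)^{1/p},
\qquad\text{respectively}\qquad
\Big(\sum_i\|x_i\|^q\Big)^{1/q}\le C\Big\|\sum_i\e_ix_i\Big\|_{L_2(X)}.
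\]
The least such $T$ is denoted $T_p(X)$. The type is \emph{nontrivial} if $p>1$. We use the following standard facts.

\begin{enumerate}
\item[(a)] For $1<r<\infty$ the space $(\bigoplus_n\ell_r^n)_2$ is uniformly convex and has type $\min\{r,2\}$. Its dual is $(\bigoplus_n\ell_{r'}^n)_2$.
\item[(b)] If $X^*$ has type $q'$, then $X$ has cotype $q$. Conversely, if $X$ has cotype $q$ and nontrivial type, then $X^*$ has type $q'$, by Pisier's $K$-convexity theorem~\cite{Pis82}.
\item[(c)] If $Y$ is a closed subspace of $X$, and both $Y$ and $X/Y$ are superreflexive, then so is $X$~\cite{ELP}. A space is superreflexive if and only if it has an equivalent uniformly convex norm~\cite{Enf}. The norm may be taken to have a modulus of power type~\cite{Pis75}, which is the form of uniform convexity used in~\cite{NS}.
\end{enumerate}

In general an extension of two spaces of type $p$ need not have type $p$. Nothing is lost if the two exponents differ. This is due to Kalton~\cite{Kal}, following~\cite{ELP}; we include a proof of the case that we need.

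\begin{lem}\label{lem:type}
Let $Y$ be a closed subspace of a Banach space $X$. If $Y$ has type $2$ and $X/Y$ has type $p<2$, then $X$ has type $p$.
\end{lem}

\begin{proof}
Let $\pi:X\to X/Y$ be the quotient map and $T=\max\{1,T_p(X/Y)\}$. Choose an odd map $\sigma:X/Y\to X$ with $\pi\sigma(z)=z$ and $\|\sigma(z)\|\le2\|z\|$. Let $x_1,\dots,x_N\in X$ be nonzero, with $\sum_i\|x_i\|^p=1$. For an interval $I\subseteq\{1,\dots,N\}$ put
\[
m(I)=\sum_{i\in I}\|x_i\|^p,\qquad S_I=\sum_{i\in I}\e_ix_i .
\]
Let $L_I=S_I$ if $I$ is a singleton, and $L_I=\sigma(\pi S_I)$ otherwise. Then $L_I$ is an odd function of $(\e_i)_{i\in I}$, we have $\pi L_I=\pi S_I$, and $\|L_I\|_{L_2(X)}\le2T\,m(I)^{1/p}$.

An interval $I$ that is not a singleton can be split into at most three \emph{children}: a median singleton, and the intervals on either side of it, each of mass at most $m(I)/2$. Start from $I_0=\{1,\dots,N\}$ and split until only singletons remain. Let $\mathcal I_k$ be the set of non-singletons of generation $k\ge0$. These are disjoint and have mass at most $2^{-k}$. For $I\in\mathcal I_k$ put
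\[
D_I=L_I-\sum_{J\text{ a child of }I}L_J .
\]
Then $D_I$ takes values in $Y$, and $\|D_I\|_{L_2(X)}\le8T\,m(I)^{1/p}$. For fixed $k$ the variables $(D_I)_{I\in\mathcal I_k}$ are independent and symmetric. Therefore
\[
\Big\|\sum_{I\in\mathcal I_k}D_I\Big\|_{L_2(X)}\le8T\,T_2(Y)\Big(\sum_{I\in\mathcal I_k}m(I)^{2/p}\Big)^{1/2}\le8T\,T_2(Y)\,2^{-k(\frac1p-\frac12)} .
\]
By telescoping, $S_{I_0}=L_{I_0}-\sum_k\sum_{I\in\mathcal I_k}D_I$. Since $p<2$, the bounds above have a sum that does not depend on $N$.
\end{proof}

\section{The large entries of a random sign matrix}\label{sec:matrices}

Throughout this section and the next we fix $1<p<2<q<\infty$ and $\alpha=\frac1p-\frac1q$. Fix also $n\ge2$, and for integers $1\le s\le n$ put
\[
\rho(s)=\min\Big\{s,\ 16\sqrt{s\log(en/s)}\Big\},\qquad K=K(n)=\max_{1\le s\le n}\frac{\rho(s)}{s^\alpha}.
\]
Then $K\ge1$, and
\begin{equation}\label{eq:K}
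\frac{\sqrt n}{K}\gtrsim_\alpha\Delta_\alpha(n).
\end{equation}
Indeed, if $\alpha<\frac12$ then $K\lesssim_\alpha n^{1/2-\alpha}$, because $t^{1/2-\alpha}\sqrt{\log(e/t)}$ is bounded on $(0,1]$. If $\alpha\ge\frac12$, put $L=\log(en)$. For $s\le L$ we have $\rho(s)s^{-\alpha}\le s^{1-\alpha}\le L^{1-\alpha}$, and for $s\ge L$ we have $\rho(s)s^{-\alpha}\le16\sqrt L\,s^{1/2-\alpha}\le16L^{1-\alpha}$.

\subsection{Small submatrices}

The first lemma is the usual union bound, familiar from the study of restricted isometries~\cite{CT}.

\begin{lem}\label{lem:matrix}
There is a symmetric $n\times n$ matrix $A=(a_{ij})$ with entries $\pm1$ such that, for all $1\le s\le n$, every $s\times s$ submatrix of $A$ has operator norm at most $\rho(s)$.
\end{lem}

\begin{proof}
The bound $s$ holds for any matrix of signs. Choose the entries on and above the diagonal independently and uniformly. For Euclidean unit vectors $x,y$, the number $\langle Ax,y\rangle$ is a sum of independent signs whose coefficients have squares summing to at most $2$. Hence $\Pr[|\langle Ax,y\rangle|>t]\le2e^{-t^2/4}$.

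The unit sphere of $\R^s$ has a $\frac14$-net of size at most $9^s$, and the norm of an $s\times s$ matrix is at most twice the maximum of its bilinear form on such a net. Write $\ell=\log(en/s)\ge1$ and take $t=8\sqrt{s\ell}$. The probability that some $s\times s$ submatrix has norm greater than $16\sqrt{s\ell}$ is at most
\[
\binom ns^2\,81^s\cdot2e^{-16s\ell}\le2e^{-9s}.
\]
The sum of these probabilities over $s$ is less than $1$.
\end{proof}

We fix such a matrix $A$. Taking $s=n$ gives
\begin{equation}\label{eq:trace}
\|A\|\le16\sqrt n,\qquad\|A\|_{S_1}\ge\frac{\|A\|_{\HS}^2}{\|A\|}\ge\frac{n^{3/2}}{16}.
\end{equation}
For $y\in\R^n$ let $y_1^*\ge\dots\ge y_n^*$ be the absolute values of its entries in decreasing order, and let $[y]_s=\frac1s(y_1^*+\dots+y_s^*)$. This is a norm, and
\begin{equation}\label{eq:avg}
y_s^*\le[y]_s\le\min\Big\{|y|_\infty,\frac{|y|_1}s\Big\}.
\end{equation}

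\begin{lem}\label{lem:single}
For every $u\in\R^n$ and $1\le s\le n$,
\[
[Au]_s\le Ks^\alpha\max\Big\{|u|_\infty,\frac{|u|_1}s\Big\}.
\]
\end{lem}

\begin{proof}
The extreme points of $\{u:|u|_\infty\le1,\ |u|_1\le s\}$ have $s$ entries equal to $\pm1$ and the others equal to $0$. For such a vector $u$ and any set $T$ of $s$ coordinates, Cauchy--Schwarz and Lemma~\ref{lem:matrix} give $\sum_{j\in T}|(Au)_j|\le\sqrt s\,\rho(s)\sqrt s$. So $[Au]_s\le\rho(s)\le Ks^\alpha$.
\end{proof}

\subsection{The twisting map}

In what follows $k$ and $l$ range over the integers with $1\le2^k,2^l\le n$. We rank the entries of a vector by decreasing absolute value, breaking ties by the order of the coordinates.

For $x\in\R^n$ let $x^{(k)}$ be the restriction of $x$ to the entries whose rank lies in $[2^k,2^{k+1})$. Then $x=\sum_kx^{(k)}$. Put $c_k(x)=2^{k/p}x^*_{2^k}$. We have
\begin{equation}\label{eq:blocks}
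|x^{(k)}|_\infty\le2^{-k/p}c_k(x),\qquad|x^{(k)}|_1\le2^{k/p'}c_k(x),\qquad\sum_kc_k(x)^p\le2|x|_p^p .
\end{equation}
The last inequality holds because the entries with rank in $(2^{k-1},2^k]$ number at least $2^{k-1}$, and each has absolute value at least $x^*_{2^k}$.

Now write
\[
Ax^{(k)}=w^{(k)}(x)+r^{(k)}(x),
\]
where $w^{(k)}(x)$ is the restriction of $Ax^{(k)}$ to its entries of rank at most $2^k$. Since $\alpha-\frac1p=-\frac1q$, Lemma~\ref{lem:single} and~\eqref{eq:blocks} give $[Ax^{(k)}]_{2^k}\le K2^{-k/q}c_k(x)$. Consequently
\begin{equation}\label{eq:wr}
|w^{(k)}(x)|_1\le K2^{k/q'}c_k(x),\qquad|r^{(k)}(x)|_\infty\le K2^{-k/q}c_k(x).
\end{equation}
Define $\Omega:\R^n\to\R^n$ by
\[
\Omega(x)=\sum_kw^{(k)}(x).
\]
Multiplying $x$ by a nonzero scalar changes none of the rankings, so $\Omega(tx)=t\,\Omega(x)$ for all $t\in\R$.

The next proposition is the heart of the construction. The splitting at level $l$ in its proof is modeled on the commutator estimates of real interpolation theory~\cite{JRW}.

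\begin{prop}\label{prop:key}
There is a constant $C_0=C_0(p,q)\ge1$, independent of $n$, such that the following hold.
\begin{enumerate}
\item For every $x\in\R^n$ we have $|Ax-\Omega(x)|_\infty\le C_0K|x|_p$.
\item If $x_1,\dots,x_N\in\R^n$ satisfy $\sum_ix_i=0$, then
\[
\Big|\sum_{i=1}^N\Omega(x_i)\Big|_q\le C_0K\sum_{i=1}^N|x_i|_p .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We have $Ax-\Omega(x)=\sum_kr^{(k)}(x)$, and $c_k(x)\le|x|_p$ for every $k$. So the first assertion follows from~\eqref{eq:wr} by summing a geometric series.

For the second, put $y=\sum_i\Omega(x_i)$ and $\delta=\min\{1/p',1/q\}$, and define
\[
b_k=\sum_ic_k(x_i),\qquad h_l=\sum_k2^{-\delta|k-l|}b_k .
\]
Note that each of $1/p,1/p',1/q,1/q'$ is at least $\delta$. By~\eqref{eq:blocks}, the triangle inequality in $\ell_p$, and Young's convolution inequality,
\begin{equation}\label{eq:h}
\Big(\sum_lh_l^q\Big)^{1/q}\le\Big(\sum_lh_l^p\Big)^{1/p}\lesssim_\delta\Big(\sum_kb_k^p\Big)^{1/p}\le2^{1/p}\sum_i|x_i|_p .
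\end{equation}

Fix $l$. Since $\sum_ix_i=0$, one vector $u$ has the two representations
\[
u=\sum_i\sum_{k>l}x_i^{(k)}=-\sum_i\sum_{k\le l}x_i^{(k)} .
\]
We use the first to bound $|u|_\infty$ and the second to bound $|u|_1$. By~\eqref{eq:blocks},
\[
|u|_\infty\le\sum_{k>l}2^{-k/p}b_k\le2^{-l/p}h_l,\qquad
2^{-l}|u|_1\le2^{-l}\sum_{k\le l}2^{k/p'}b_k\le2^{-l/p}h_l .
\]
Lemma~\ref{lem:single} therefore gives $[Au]_{2^l}\le K2^{-l/q}h_l$. Next, by the definition of $\Omega$,
\[
y=Au+\sum_i\sum_{k\le l}w^{(k)}(x_i)-\sum_i\sum_{k>l}r^{(k)}(x_i).
\]
Apply the norm $[\,\cdot\,]_{2^l}$ and use~\eqref{eq:avg} and~\eqref{eq:wr}. We get
\[
y^*_{2^l}\le K2^{-l/q}h_l+K2^{-l}\sum_{k\le l}2^{k/q'}b_k+K\sum_{k>l}2^{-k/q}b_k\le2K2^{-l/q}h_l .
\]
This holds for every $l$, so
\[
|y|_q^q\le\sum_l2^l\big(y^*_{2^l}\big)^q\le(2K)^q\sum_lh_l^q .
\]
Now use~\eqref{eq:h}.
\end{proof}

\section{From sign matrices to uniformly convex spaces}\label{sec:space}

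\subsection{The finite dimensional pieces}

Let $Z_n$ be the space $\R^n\times\R^n$ equipped with
\[
\|(y,x)\|=\inf\bigg\{\Big|y-\frac1K\sum_{i=1}^N\Omega(x_i)\Big|_q+\sum_{i=1}^N|x_i|_p\ :\ N\ge1,\ x=\sum_{i=1}^Nx_i\bigg\}.
\]
Let $Y_n=\R^n\times\{0\}$. For $1\le i,j\le n$ define vectors $v_i\in Z_n$ and linear functionals $\phi_j$ on $Z_n$ by
\[
v_i=(0,e_i),\qquad\phi_j(y,x)=\frac1K(Ax)_j-y_j ,
\]
where $e_1,\dots,e_n$ is the standard basis of $\R^n$.

\begin{lem}\label{lem:Z}
The formula above defines a norm, with the following properties.
\begin{enumerate}
\item $C_0^{-1}|y|_q\le\|(y,0)\|\le|y|_q$ for every $y\in\R^n$.
\item The map $(y,x)\mapsto x$ identifies $Z_n/Y_n$ isometrically with $\ell_p^n$.
\item $\|v_i\|\le2$, $\|\phi_j\|\le C_0$ and $\phi_j(v_i)=a_{ji}/K$ for all $i,j$.
\end{enumerate}
\end{lem}

\begin{proof}
The formula is homogeneous because $\Omega$ is, and it is subadditive because decompositions can be concatenated. Clearly $\|(y,x)\|\ge|x|_p$, with equality if $y=\Omega(x)/K$. Also $\|(y,0)\|\le|y|_q$. If $\sum_ix_i=0$, then Proposition~\ref{prop:key}(2) gives
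\[
|y|_q\le\Big|y-\frac1K\sum_i\Omega(x_i)\Big|_q+C_0\sum_i|x_i|_p .
\]
This proves that we have a norm, and that (1) and (2) hold.

The vector $\Omega(e_i)$ has a single nonzero entry, equal to $\pm1$. Hence $\|v_i\|\le1+1/K\le2$. For any decomposition $x=\sum_ix_i$,
\[
\phi_j(y,x)=\frac1K\sum_i\big(Ax_i-\Omega(x_i)\big)_j-\Big(y-\frac1K\sum_i\Omega(x_i)\Big)_j .
\]
So $\|\phi_j\|\le C_0$ by Proposition~\ref{prop:key}(1). The formula for $\phi_j(v_i)$ is immediate.
\end{proof}

\subsection{The space}

Put
\[
X=\Big(\bigoplus_{n\ge2}Z_n\Big)_2,\qquad Y=\Big(\bigoplus_{n\ge2}Y_n\Big)_2\subseteq X .
\]

\begin{prop}\label{prop:X}
The space $X$ is superreflexive, and it has type $p$ and cotype $q$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:Z}, $Y$ is isomorphic to $(\bigoplus_n\ell_q^n)_2$ and $X/Y$ is isometric to $(\bigoplus_n\ell_p^n)_2$. So $X$ is superreflexive by facts (a) and (c) of Section~\ref{sec:background}. Since $Y$ has type $2$ and $X/Y$ has type $p$, Lemma~\ref{lem:type} shows that $X$ has type $p$.

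The subspace $Y^\perp=(X/Y)^*$ of $X^*$ is isometric to $(\bigoplus_n\ell_{p'}^n)_2$, which has type $2$. The quotient $X^*/Y^\perp=Y^*$ is isomorphic to $(\bigoplus_n\ell_{q'}^n)_2$, which has type $q'<2$. By Lemma~\ref{lem:type} again, $X^*$ has type $q'$. Hence $X$ has cotype $q$, by fact (b).
\end{proof}

We let $X_{p,q}$ be $X$ with an equivalent uniformly convex norm. Renorming affects the statements of Section~\ref{sec:intro} only through constants depending on $p$ and $q$, so we continue to work with $X$. We regard $Z_n$ as a subspace of $X$, and extend each $\phi_j$ by zero to the other summands.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E_n\subseteq Z_n$ be the span of $v_1,\dots,v_n$, and let $S:E_n\to\ell_2^n$ be an isomorphism. The vectors $\xi_i=Sv_i$ and $\eta_j=(S^{-1})^*(\phi_j|_{E_n})$ satisfy $\langle\eta_j,\xi_i\rangle=a_{ji}/K$. The trace norm of a product of two matrices is at most the product of their Hilbert--Schmidt norms. Therefore
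\[
\frac{\|A\|_{S_1}}K\le\Big(\sum_j|\eta_j|_2^2\Big)^{1/2}\Big(\sum_i|\xi_i|_2^2\Big)^{1/2}\le2C_0\,n\,\|S\|\,\|S^{-1}\| .
\]
By~\eqref{eq:trace} we get $d(E_n,\ell_2^n)\ge\sqrt n/(32C_0K)$. In view of~\eqref{eq:K}, this proves the first assertion.

For the second we use trace duality, as in~\cite{JKMR}. Define $T_n:X\to X$ by
\begin{equation}\label{eq:Tn}
T_nz=\frac1n\sum_{j=1}^n\phi_j(z)\,v_j .
\end{equation}
Its restriction to $E_n$ has the matrix $A/(nK)$ in the basis $(v_i)$. As $A$ is symmetric, this restriction is diagonalizable with real eigenvalues $\mu_1,\dots,\mu_n$, and~\eqref{eq:trace} gives
\begin{equation}\label{eq:eigs}
\sum_{i=1}^n|\mu_i|=\frac{\|A\|_{S_1}}{nK}\ge\frac{\sqrt n}{16K}.
\end{equation}
The eigenvalues of one of the two signs contribute at least half of this sum. Let $F\subseteq E_n$ be the span of the corresponding eigenvectors, and let $P$ be a projection from $X$ onto $F$. The operator $PT_n$ has range in $F$ and agrees with $T_n$ on $F$, so its trace is that of $T_n|_F$. Thus
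\[
\frac{\sqrt n}{32K}\le|\tr(PT_n)|=\Big|\frac1n\sum_{j=1}^n\phi_j(Pv_j)\Big|\le2C_0\|P\| ,
\]
and we conclude by~\eqref{eq:K}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nuclear}]
By~\eqref{eq:Tn} and Lemma~\ref{lem:Z}, each $T_n$ has nuclear norm at most $2C_0$. So $T=\sum_{k\ge1}k^{-2}T_{2^k}$ is nuclear. For $n=2^k$ it acts on $E_n$ as $k^{-2}T_n$. Let $1\le r<2$. By H\"older's inequality, \eqref{eq:eigs} and~\eqref{eq:K}, the eigenvalues of $T|_{E_n}$ have $\ell_r$ norm at least
\[
k^{-2}\,n^{\frac1r-1}\,\frac{\sqrt n}{16K}\gtrsim_\alpha k^{\alpha-3}\,2^{k(\frac1r-\frac12)} ,
\]
which tends to infinity with $k$. The case $r<1$ follows.
\end{proof}

\begin{rem}
By~\eqref{eq:KRT}, both $Y$ and $X/Y$ satisfy~\eqref{eq:poly}. So the class of spaces satisfying~\eqref{eq:poly} is not closed under extensions.
\end{rem}

\section{Averaging on dense expanders}\label{sec:graphs}

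We first prove the upper bound in Theorem~\ref{thm:graphs}, for arbitrary bounded kernels. Type alone, or cotype alone, would give the exponent $1/p'$ or $1/q$. To add the two exponents we sample a complete bipartite subgraph of logarithmic size. Its two sides are strongly correlated, but each side by itself is nearly a sequence of independent samples with independent signs.

\begin{prop}\label{prop:kernel}
Suppose that $X$ has type $p$ and $X^*$ has type $q'$. Let $U,V$ be finite sets with their uniform probability measures. Let $W:U\times V\to[-1,1]$ be the kernel of an operator of norm at most $\eta\in(0,1]$ between $L_2(U)$ and $L_2(V)$. Then for all $f\in L_2(U;X)$ and $g\in L_2(V;X^*)$ of norm at most $1$,
\[
Q(f,g):=\E_{u,v}\big[W(u,v)\langle f(u),g(v)\rangle\big]\lesssim T_p(X)\,T_{q'}(X^*)\Big(\log\frac2\eta\Big)^{-\frac1{p'}-\frac1q}.
\]
\end{prop}

\begin{proof}
Let $m=\lfloor\frac1{11}\log_2(1/\eta)\rfloor$. Since $Q(f,g)\le1$, we may assume that $m\ge1$. Put $\theta=m4^m\eta$. As $\eta\le2^{-11m}$ and $m\le2^m$,
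\begin{equation}\label{eq:small}
4m^52^m\theta\le1 .
\end{equation}
Setting $f$ and $g$ to zero where their norms exceed $m$ changes each of them by at most $1/m$ in $L_1$. So it changes $Q(f,g)$ by at most $2/m$. Since $\frac1{p'}+\frac1q\le1$, we may assume that $\|f\|,\|g\|\le m$ everywhere.

For $x=(u,\delta)\in U\times\{\pm1\}$ and $y=(v,\e)\in V\times\{\pm1\}$ put
\[
\kappa(x,y)=1+\delta\e\,W(u,v)\in[0,2].
\]
The mean of $\kappa$ in either variable is $1$. Let $x_r=(u_r,\delta_r)$ and $y_s=(v_s,\e_s)$, for $1\le r,s\le m$, be independent and uniform. For $0\le a\le m$ define
\[
\zeta_a=\E_y\prod_{r\le a}\kappa(x_r,y),
\]
a function of $x_1,\dots,x_a$, with $\zeta_0=1$. We claim that
\begin{equation}\label{eq:zeta}
\E\big|\zeta_a^b-1\big|\le2a\theta\qquad\text{for all integers }0\le a,b\le m .
\end{equation}
This is clear if $a=0$ or $b=0$; we argue by induction on $a$. We have
\[
\zeta_a-\zeta_{a-1}=\delta_a\,\E_v\big[W(u_a,v)h(v)\big],\qquad\text{where }h(v)=\E_\e\Big[\e\prod_{r<a}\kappa\big(x_r,(v,\e)\big)\Big].
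\]
The function $h$ is bounded by $2^m$ and does not depend on $x_a$. So the expectation of $|\zeta_a-\zeta_{a-1}|$ over $x_a$ is at most $2^m\eta$. Moreover $0\le\zeta_a\le2\zeta_{a-1}$, whence $|\zeta_a^b-\zeta_{a-1}^b|\le b(2\zeta_{a-1})^{b-1}|\zeta_a-\zeta_{a-1}|$. It follows that
\[
\E\big|\zeta_a^b-\zeta_{a-1}^b\big|\le\theta\,\E\,\zeta_{a-1}^{b-1}\le2\theta ,
\]
by the inductive hypothesis and $2m\theta\le1$. This proves~\eqref{eq:zeta}.

Now consider
\[
\Lambda=\prod_{r,s\le m}\kappa(x_r,y_s)\ge0,\qquad F=\sum_{r\le m}\delta_rf(u_r),\qquad G=\sum_{s\le m}\e_sg(v_s).
\]
The conditional expectation of $\Lambda$ given $x_1,\dots,x_m$ is $\zeta_m^m$, and $\|F\|\le m^2$. By~\eqref{eq:zeta}, \eqref{eq:small}, the type inequality and Jensen's inequality,
\[
\E\big[\Lambda\|F\|^2\big]\le\E\|F\|^2+2m^5\theta\le T_p(X)^2m^{2/p}+1 .
\]
Exchanging the roles of $U$ and $V$ gives $\E[\Lambda\|G\|^2]\le T_{q'}(X^*)^2m^{2/q'}+1$. By Cauchy--Schwarz,
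\begin{equation}\label{eq:above}
\E\big[\Lambda\langle F,G\rangle\big]\le2\,T_p(X)\,T_{q'}(X^*)\,m^{\frac1p+\frac1{q'}} .
\end{equation}

To evaluate the left side, note that $\E[\Lambda\mid x_1,y_1]=\kappa(x_1,y_1)M(x_1,y_1)$, where
\[
M(x_1,y_1)=\E\Big[\zeta_m^{m-1}\prod_{r=2}^m\kappa(x_r,y_1)\ \Big|\ x_1,y_1\Big].
\]
The product inside is at most $2^m$ and has conditional expectation $1$. So $\E|M-1|\le2^{m+1}m\theta$ by~\eqref{eq:zeta}. By symmetry among the $m^2$ pairs $(r,s)$,
\[
\E\big[\Lambda\langle F,G\rangle\big]=m^2\,\E\big[\kappa(x_1,y_1)M(x_1,y_1)\,\delta_1\e_1\langle f(u_1),g(v_1)\rangle\big].
\]
Replacing $M$ by $1$ changes the right side by at most $m^2\cdot2m^2\cdot2^{m+1}m\theta\le1$, and turns it into $m^2Q(f,g)$. Together with~\eqref{eq:above} this gives
\[
Q(f,g)\le3\,T_p(X)\,T_{q'}(X^*)\,m^{\frac1p+\frac1{q'}-2}.
\]
Finally, $\frac1p+\frac1{q'}-2=-\frac1{p'}-\frac1q$ and $m\asymp\log(2/\eta)$.
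\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
(1) Let $W(u,v)=1$ if $u\sim v$, and $W(u,v)=-1$ otherwise. The operator with kernel $W$ annihilates constants. On functions of mean zero it is the operator that averages over neighbors. So its norm on real functions is $\lambda_\R(G)$, and its norm on $X$-valued functions is at least $\lambda_X(G)$. By fact (b) of Section~\ref{sec:background}, $X^*$ has type $q'$. Apply Proposition~\ref{prop:kernel}, noting that $\frac1{p'}+\frac1q=1-\alpha$.

(2) Let both sides of $G_n$ be copies of $\{1,\dots,n\}\times\{\pm1\}$, and join $(i,\delta)\in U$ to $(j,\e)\in V$ if $a_{ji}=\delta\e$. This graph is $n$-regular, so it is half-dense. Averaging over neighbors sends a function of mean zero that does not depend on $\delta$ to zero. It sends the function $(i,\delta)\mapsto\delta z_i$ to
\[
(j,\e)\mapsto\frac\e n\sum_ia_{ji}z_i .
\]
Hence $\lambda_\R(G_n)=\|A\|/n\le16/\sqrt n$. Now take $z_i=v_i\in X$. We have $\|v_i\|\le2$, while
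\[
\phi_j\Big(\frac1n\sum_ia_{ji}v_i\Big)=\frac1K\qquad\text{for every }j .
\]
Thus $\lambda_X(G_n)\ge1/(2C_0K)\gtrsim_{p,q}(\log n)^{\alpha-1}$, by~\eqref{eq:K}. The reverse inequality is part (1).
\end{proof}

\section{A logarithmic upper bound}\label{sec:upper}

Quantitative forms of the Milman--Wolfson theorem go back to Pisier~\cite{Pis79}. We record one here for comparison with Theorem~\ref{thm:main}.

\begin{prop}\label{prop:upper}
Let $X$ have type $p>1$ and cotype $q$, and let $\gamma=\max\{1/p',1/q\}$. Then for $n\ge3$,
\[
d_n(X)\lesssim_{X,p,q}\sqrt n\,\Big(\frac{\log\log n}{\log n}\Big)^{\gamma}.
\]
\end{prop}

Since $1-\alpha=\frac1{p'}+\frac1q\le2\gamma$, the power of the logarithm in Theorem~\ref{thm:main} is optimal up to a factor $2$.

\begin{proof}
We use two known results. The first is the criterion of Lindenstrauss, Pe\l czy\'nski and Kwapie\'n (see~\cite[Ch.~2]{Pis86}). For an $n$-dimensional space $E$, the distance $d(E,\ell_2^n)$ is the supremum of $\|B\|_{S_1}$ over all matrices $B=(\psi_j(z_i))$, where $z_i\in E$ and $\psi_j\in E^*$ are finite families of nonzero elements with $\sum_i\|z_i\|^2=\sum_j\|\psi_j\|^2=1$.

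The second is due to Mendelson and Vershynin~\cite[Thm.~1]{MV}. Let $\mathcal F$ be a class of functions bounded by $1$ on a probability space. A finite set $\Sigma$ is \emph{$t$-shattered} by $\mathcal F$ if there is $h:\Sigma\to\R$ such that, for each $\Sigma'\subseteq\Sigma$, some member of $\mathcal F$ is at most $h$ on $\Sigma'$ and at least $h+t$ on $\Sigma\setminus\Sigma'$. There are absolute constants $c,C>0$ such that, for $0<t<1$, if no set of more than $m$ points is $ct$-shattered, then $\mathcal F$ can be covered by $(2/t)^{Cm}$ balls of radius $t$ in $L_2$.

Let $E\subseteq X$ have dimension $n$, and let $B$ be as above. Give the index $i$ the probability $\|z_i\|^2$. Let $\mathcal F$ consist of the functions $i\mapsto\psi(z_i/\|z_i\|)$, where $\psi$ is in the unit ball of $E^*$. If a set $\Sigma$ of $m$ indices is $t$-shattered, then
\[
\frac{mt}2\le\E\Big\|\sum_{i\in\Sigma}\e_i\frac{z_i}{\|z_i\|}\Big\|\le T_p(X)\,m^{1/p},
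\]
so $m\lesssim_{X,p}t^{-p'}$. We may assume that $n$ is large. Take $t$ to be a sufficiently large constant multiple of $(\log\log n/\log n)^{1/p'}$. Then $\mathcal F$ is covered by at most $\sqrt n$ balls of radius $t$.

Replace each function $\psi_j/\|\psi_j\|\in\mathcal F$ by the center of a ball containing it. This shows that $B$ is within Hilbert--Schmidt distance $t$ of a matrix of rank at most $\sqrt n$. Since $\|B\|_{\HS}\le1$, the $\lfloor\sqrt n\rfloor$ largest singular values of $B$ sum to at most $n^{1/4}$. The squares of the others sum to at most $t^2$, and at most $n$ of them are nonzero. Hence $\|B\|_{S_1}\le n^{1/4}+t\sqrt n$. This is the asserted bound with the exponent $1/p'$.

For the exponent $1/q$, apply the same argument to $E^*$. It is a quotient of $X^*$, so $T_{q'}(E^*)\le T_{q'}(X^*)<\infty$ by fact (b), and $d(E^*,\ell_2^n)=d(E,\ell_2^n)$.
\end{proof}

\begin{thebibliography}{99}

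\bibitem{Bou} J.~Bourgain, A Hausdorff--Young inequality for $B$-convex Banach spaces, \emph{Pacific J. Math.} 101 (1982), 255--262.

\bibitem{CT} E.~Cand\`es and T.~Tao, Decoding by linear programming, \emph{IEEE Trans. Inform. Theory} 51 (2005), 4203--4215.

\bibitem{Enf} P.~Enflo, Banach spaces which can be given an equivalent uniformly convex norm, \emph{Israel J. Math.} 13 (1972), 281--288.

\bibitem{ELP} P.~Enflo, J.~Lindenstrauss and G.~Pisier, On the ``three space problem'', \emph{Math. Scand.} 36 (1975), 199--210.

\bibitem{JRW} B.~Jawerth, R.~Rochberg and G.~Weiss, Commutator and other second order estimates in real interpolation theory, \emph{Ark. Mat.} 24 (1986), 191--219.

\bibitem{JKMR} W.~B.~Johnson, H.~K\"onig, B.~Maurey and J.~R.~Retherford, Eigenvalues of $p$-summing and $\ell_p$-type operators in Banach spaces, \emph{J. Funct. Anal.} 32 (1979), 353--380.

\bibitem{Kal} N.~J.~Kalton, Convexity, type and the three space problem, \emph{Studia Math.} 69 (1981), 247--287.

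\bibitem{KP} N.~J.~Kalton and N.~T.~Peck, Twisted sums of sequence spaces and the three space problem, \emph{Trans. Amer. Math. Soc.} 255 (1979), 1--30.

\bibitem{KRT} H.~K\"onig, J.~R.~Retherford and N.~Tomczak-Jaegermann, On the eigenvalues of $(p,2)$-summing operators and constants associated with normed spaces, \emph{J. Funct. Anal.} 37 (1980), 88--126.

\bibitem{dLMdlS} T.~de Laat, M.~Mimura and M.~de la Salle, On strong property (T) and fixed point properties for Lie groups, \emph{Ann. Inst. Fourier} 66 (2016), 1859--1893.

\bibitem{dLdlS} T.~de Laat and M.~de la Salle, Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders, \emph{J. Reine Angew. Math.} 737 (2018), 49--69; arXiv:1403.6415.

\bibitem{dLdlS23} T.~de Laat and M.~de la Salle, Actions of higher rank groups on uniformly convex Banach spaces, preprint, 2023.

\bibitem{Laf08} V.~Lafforgue, Un renforcement de la propri\'et\'e (T), \emph{Duke Math. J.} 143 (2008), 559--602.

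\bibitem{Laf09} V.~Lafforgue, Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide, \emph{J. Topol. Anal.} 1 (2009), 191--206.

\bibitem{MV} S.~Mendelson and R.~Vershynin, Entropy and the combinatorial dimension, \emph{Invent. Math.} 152 (2003), 37--55.

\bibitem{MW} V.~D.~Milman and H.~Wolfson, Minkowski spaces with extremal distance from the Euclidean space, \emph{Israel J. Math.} 29 (1978), 113--131.

\bibitem{NS} A.~Naor and L.~Silberman, Poincar\'e inequalities, embeddings, and wild groups, \emph{Compos. Math.} 147 (2011), 1546--1572; arXiv:1005.4084.

\bibitem{Opp} I.~Oppenheim, Banach property (T) for $\mathrm{SL}_n(\Z)$ and its applications, \emph{Invent. Math.} 234 (2023), 893--930.

\bibitem{Pis75} G.~Pisier, Martingales with values in uniformly convex spaces, \emph{Israel J. Math.} 20 (1975), 326--350.

\bibitem{Pis79} G.~Pisier, Sur les espaces de Banach de dimension finie \`a distance extr\'emale d'un espace euclidien, \emph{S\'eminaire d'Analyse Fonctionnelle 1978--1979}, Exp.~16, \'Ecole Polytechnique, Palaiseau.

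\bibitem{Pis82} G.~Pisier, Holomorphic semi-groups and the geometry of Banach spaces, \emph{Ann. of Math.} 115 (1982), 375--392.

\bibitem{Pis86} G.~Pisier, \emph{Factorization of linear operators and geometry of Banach spaces}, CBMS Regional Conference Series in Mathematics 60, Amer. Math. Soc., 1986.

\bibitem{TJ79} N.~Tomczak-Jaegermann, Computing $2$-summing norm with few vectors, \emph{Ark. Mat.} 17 (1979), 273--277.

\bibitem{TJbook} N.~Tomczak-Jaegermann, \emph{Banach--Mazur distances and finite-dimensional operator ideals}, Pitman Monographs and Surveys in Pure and Applied Mathematics 38, Longman, 1989.

\end{thebibliography}

\end{document}
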